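\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rems}[equation]{Remarks}
\newcommand{\subs}[1]{\medskip\refstepcounter{equation}\noindent{\bf(\theequation) #1.}\ }
\newcommand{\g}{\mathfrak g}
\newcommand{\be}{\mathfrak b}
\newcommand{\ce}{\mathfrak c}
\newcommand{\te}{\mathfrak t}
\newcommand{\BH}{\mathbb H}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sig}{\operatorname{Sig}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hom}{\operatorname{Hom}}
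\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Ad-nilpotent ideals and unitarity]{Ad-nilpotent ideals, Green functions,\\ and the spherical unitary dual}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
Let $\g$ be a complex semisimple Lie algebra of rank $n$, with Weyl group $W$ and Borel subalgebra $\be$. The {\sf ad}-nilpotent ideals of $\be$ label the dominant regions of the Catalan arrangement \cite{shi}. In \cite{pan}, Panyushev develops the enumerative theory of these regions and of their ``short'' analogues, and points to a connection with nilpotent orbits. The same regions govern a basic problem of harmonic analysis, namely, which spherical representations of a split $p$-adic group are unitary. The goal of this paper is to answer that question by one formula, valid in all types, in terms of the ideal attached to a region.

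By the work of Barbasch and Moy \cite{BM1,BM2}, the problem reduces to the graded affine Hecke algebra $\BH$ of $\g$, where $\g$ is the Lie algebra of the dual group. Each point $\nu$ of the closed dominant chamber gives a simple spherical $\BH$-module $L(\nu)$. The signature of its invariant form can change only at the hyperplanes of the Catalan arrangement.

Two approaches to these forms have been used. The first is to compute signatures on a few small $W$-types and to prove unitarity in the remaining cases by deformation. This has produced lists of the unitary $L(\nu)$, type by type and with computer assistance in type $\mathbf E$; see \cite{tadic,muic,barb,ciu,BC1}. The second, developed for real groups in \cite{ALTV} and taken up for $\BH$ in \cite{BC2}, passes to an auxiliary form and follows its signature recursively across the walls. For real groups there is also a criterion in terms of the Hodge filtration \cite{DV}. As far as we know, no closed formula for the signature of $L(\nu)$ was available, even for generic $\nu$.

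Here are our main results. Let $\ce$ be the {\sf ad}-nilpotent ideal spanned by the root spaces $\g_\gamma$ with $\gamma(\nu)>1$, and let $e$ be a generic element of the $1$-eigenspace of $\nu$ in $\g$. Write $\mu$ for the Springer resolution and $A$ for the reductive centralizer of $(\nu,e)$. Using the Springer action of $W$, set
\[
 Q_\nu(q)=\sum_{j\ge0}\bigl[H_c^{2j+2\dim\ce}\bigl(\mu^{-1}(e+\ce)\bigr)^A\bigr]\,q^j .
\]
We prove that, for every $\nu$,
\begin{center}
\sl the signature character of the auxiliary form on $L(\nu)$ equals $Q_\nu(-1)$.
\end{center}
This gives the signature on all $W$-types at once, and hence a uniform description of the spherical unitary dual (Theorem~\ref{main}). For instance, if $-1\in W$, then $L(\nu)$ is unitary if and only if
\[
 Q_\nu(-w;-q)=Q_\nu(w;q)\qquad\text{for all } w\in W .
\]

If $\nu$ lies in a region, then $e=0$ and $Q_\nu$ is the mean value of the Green functions over $\ce$. It can also be read from a Hessenberg variety, or from modules of logarithmic derivations (Theorem~\ref{three}). Two consequences, for $-1\in W$, are as follows. The number of negative eigenvalues of the form on the reflection representation is the number of even exponents of the arrangement of roots outside $\ce$. And if the region is unitary, then the number of $\BF_q$-points of $\ce$ in each nilpotent orbit is an \emph{even} polynomial in $q$; counting with local systems makes this condition sufficient as well (Theorem~\ref{even}). We obtain the signatures for the regions of Panyushev's semi-Catalan arrangement, too.

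We do not derive the known lists from the criterion, except in an example, and we do not treat arbitrary unequal parameters; see Remarks~\ref{open}.

The paper is organized as follows. Sections~\ref{prelim} and \ref{springer} fix notation and review the geometric construction of $L(\nu)$. In Section~\ref{sign}, we express the signature as the difference of the signatures of two projective torus quotients, and compute these by the Hodge index theorem. Unitarity is treated in Section~\ref{unit}, and the Catalan and semi-Catalan regions in Section~\ref{reg}. Section~\ref{numer} contains examples.

The auxiliary form is that of \cite{BC2}, and the idea that its signature should be of Hodge-theoretic nature comes from \cite{ALTV,DV}. The relation between sums over ideals, Green functions and Hessenberg varieties is found in \cite{PS} and, for $GL_n$, in \cite{gagnon}. The relation between Hessenberg varieties and derivations goes back to \cite{AHMMS}.

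\section{Notation and other preliminaries}\label{prelim}

\subs{Main notation}
$G$ is the adjoint group of $\g$, $\te\subset\be$ is a Cartan subalgebra, and $V=\te_\BR$. The roots $\Delta\supset\Delta^+\supset\Pi$ lie in $V^*$, and $w_0$ is the longest element of $W$.

For a dominant $\nu\in V$, we write $\g_i$ for the $i$-eigenspace of $\nu$ in $\g$, and $\g_{>i}=\bigoplus_{j>i}\g_j$. Then $\ce=\g_{>1}$ is an {\sf ad}-nilpotent ideal of $\be$. If $I\subset\Delta^+$ is the set of roots of an {\sf ad}-nilpotent ideal, the corresponding region $R_I$ consists of the strictly dominant $\nu$ with $\gamma(\nu)>1$ for $\gamma\in I$ and $\gamma(\nu)<1$ for $\gamma\in\Delta^+\setminus I$.

Cohomology has real coefficients. If $Q(q)$ is a polynomial whose coefficients are representations, then $Q(w;q)$ is its character at $w$.

\subs{Signature characters}
Let $E$ be a real representation of a finite group $\Gamma$ with an invariant symmetric form, possibly degenerate. There is an orthogonal $\Gamma$-stable decomposition of $E$ into the radical, a positive definite part $E^+$, and a negative definite part $E^-$. The virtual representation $\Sig(E)=[E^+]-[E^-]$ is the \emph{signature character}. It is constant in continuous families of nondegenerate forms.

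\begin{lem}\label{lagr}
Let $E$ and $E'$ carry nondegenerate invariant forms, and let $F\subset E\oplus E'$ be a $\Gamma$-stable subspace with $F=F^\perp$. Equip $F$ with the pull-back of the form on $E$. Then $\Sig(F)=\Sig(E)$.
\end{lem}
\begin{proof}
Let $F_1$ be the projection of $F$ to $E$, so that $\Sig(F)=\Sig(F_1)$. The orthogonal complement of $F_1$ in $E$ is $F^\perp\cap E=F\cap E\subset F_1$. Hence $E$ is the orthogonal sum of $F_1/F_1^\perp$ and a hyperbolic space $F_1^\perp\oplus(F_1^\perp)^*$. The latter has signature character $0$.
\end{proof}

\subs{The graded Hecke algebra}
The algebra $\BH$ is generated by $\BR W$ and $\BR[V]$, subject to the relations
\begin{equation}\label{rel}
 \lambda\, s_\alpha-s_\alpha\, s_\alpha(\lambda)=\lambda(\alpha^\vee)\qquad(\alpha\in\Pi,\ \lambda\in V^*).
\end{equation}
Its centre is $\BR[V]^W$. The module $L(\nu)$ is the unique simple module with central character $W\nu$ that has a nonzero $W$-fixed vector. This \emph{spherical vector} is unique up to a scalar.

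Let $\delta$ denote both the involution $-w_0$ of $V$ and the automorphism of $\BH$ that it induces; thus $\delta(w)=w_0ww_0$. There are two anti-involutions of $\BH$, see \cite{BC2}:
\[
 w^\bullet=w^{-1},\quad \lambda^\bullet=\lambda;\qquad\quad x^*=w_0\,\delta(x)^\bullet\, w_0 .
\]
A module is \emph{unitary} if it has a positive definite $*$-invariant form. By \cite{BM1,BM2}, $L(\nu)$ is unitary if and only if the spherical representation with real Satake parameter $\nu$ is. The $*$-dual of $L(\nu)$ has central character $-W\nu$, so unitarity requires $\delta\nu=\nu$.

\section{Springer fibres and spherical modules}\label{springer}

\noindent
This section is a review. Let $\cB$ be the flag variety, $\cN$ the nilpotent cone, and $\mu:T^*\cB\to\cN\subset\g$ the Springer resolution, with fibres $\cB_x$. An element $(g,z)\in G\times\BC^*$ acts on $\g$ by $x\mapsto z^{-1}\Ad(g)x$.

The map $\mu$ is semismall, and $W$ acts on the equivariant complex $K=R\mu_*\BR$ by algebraic correspondences \cite{BoM,CG}. We normalize the action so that $K^W=\BR_\cN$. It preserves the self-duality of $K$. Thus $W$ acts on the ordinary, compactly supported, and equivariant cohomology of every space obtained from $T^*\cB$ by base change over $\g$. This action is functorial, commutes with classes pulled back from the base, and preserves Poincar\'e pairings and mixed Hodge structures.

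Fix a dominant $\nu$. Let $e$ lie in the dense orbit of the centralizer $G_0$ of $\nu$ in $\g_1$. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\g_0$ and $f\in\g_{-1}$. Let $\widehat A$ be the stabilizer of $(\nu,e,h,f)$ in $\operatorname{Aut}(\g)$, and put
\[
 A=\widehat A\cap G,\qquad \Gamma=W\rtimes\pi_0(\widehat A).
\]
Here $\widehat A$ acts on $W$ through diagram automorphisms. The group $\Gamma$ acts on all the cohomology groups considered below.

Let $\cS=e+\g^f$ be the Slodowy slice and $Y=\mu^{-1}(\cS)$. The variety $Y$ is smooth of dimension $2d$, where $d=\dim\cB_e$, and it retracts onto $\cB_e$. Since $[\g_0,e]=\g_1$ and $\g=[\g,e]\oplus\g^f$, we have
\begin{equation}\label{isol}
 \g^f\cap\g_1=0 .
\end{equation}
We use the following theorem of De Concini, Lusztig and Procesi \cite{DLP}.
\begin{equation}\label{dlp}
\parbox{.85\textwidth}{\sl For any subtorus of $G\times\BC^*$ fixing $e$, the cohomology of its fixed point set in $\cB_e$ is even, and $H^{2j}$ is of Hodge type $(j,j)$.}
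\end{equation}

Let $T_\nu\subset G\times\BC^*$ be the smallest algebraic torus whose Lie algebra contains $(\nu,1)$. It acts on $Y$ and commutes with $\widehat A$. By \eqref{isol}, its fixed point set $Y^\nu$ lies in $\cB_e$; hence it is smooth and projective. By \eqref{dlp}, $H^*_{T_\nu}(Y)$ is a free module over $H^*_{T_\nu}(\mathrm{pt})$. Let $E(\nu)$ be its specialization at the point $(\nu,1)$. The localization theorem identifies $E(\nu)$ with $H^*(Y^\nu)$. Therefore the equivariant Poincar\'e pairing gives a nondegenerate $\Gamma$-invariant form on $E(\nu)$:
\begin{equation}\label{form}
 \langle a,b\rangle=\int_{Y^\nu}\frac{ab}{\mathrm{Eu}} ,
\end{equation}
where $\mathrm{Eu}$ is the equivariant Euler class of the normal bundle, evaluated at $(\nu,1)$.

Let $\lambda\in V^*$ act on $E(\nu)$ by the equivariant Chern class attached to it. The following is due to Lusztig \cite{lus}; see also \cite[Ch.~8]{CG}. The simplicity assertion uses the fact that the orbit of $e$ is dense in $\g_1$.

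\begin{prop}\label{std}
$E(\nu)$ is an $\BH$-module with central character $W\nu$. For every irreducible representation $\varphi$ of $\pi_0(A)$, the module $\Hom_A(\varphi,E(\nu))$ is either simple or zero.
\end{prop}

The class $1$ is fixed by $\Gamma$. It follows that
\[
 L(\nu)=E(\nu)^A ,
\]
with spherical vector $1$. Multiplication by a cohomology class is self-adjoint for \eqref{form}, so this form is $\bullet$-invariant. We call its restriction to $L(\nu)$, with the sign chosen so that $\langle1,1\rangle>0$, the \emph{$\bullet$-form}.

\section{Signatures and attracting sets}\label{sign}

\noindent
The affine space $e+\ce$ lies in $\cN$ and is $\widehat A$-stable. Set
\[
 \widetilde Q_\nu(q)=\sum_j\bigl[H_c^{2j+2\dim\ce}(\mu^{-1}(e+\ce))\bigr]\,q^j .
\]
Its coefficients are representations of $\Gamma$, and $Q_\nu=\widetilde Q_\nu^{\,A}$. Since $K^W=\BR_\cN$, the $W$-invariant part of $\widetilde Q_\nu(q)$ equals $1$.

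\begin{thm}\label{sigthm}
For every dominant $\nu$, we have $\Sig E(\nu)=\pm\,\widetilde Q_\nu(-1)$ as virtual representations of $\Gamma$. Moreover, $[E(\nu)]=\widetilde Q_\nu(1)$ as representations of $A$.
\end{thm}

\begin{proof}
1. \emph{Reduction to rational $\nu$.}
The points $(\nu',1)$ of the real Lie algebra of $T_\nu$ with $\nu'$ rational accumulate at $(\nu,1)$. They are fixed by $\widehat A$. If $\nu'$ is close to $\nu$, then $\g_0$, $\g_{\pm1}$, $\ce$ and $Y^\nu$ do not change. The spaces $E(\nu')$, with the forms \eqref{form}, vary in a continuous nondegenerate family. So we may assume that $m\nu$ is a cocharacter for some integer $m>0$.

Consider two commuting actions of $\BC^*$ on $\cS$, and their natural lifts to $Y$:
\[
 \kappa(z)x=z^{2}\Ad(z^{-h})x,\qquad \xi(z)x=z^{-m}\Ad(z^{m\nu})x .
\]
Both fix $e$, so we regard $\cS\cong\g^f$ as a representation of the two-dimensional torus $T=\kappa\times\xi$. Its weights $(a,b)$ satisfy $a>0$ and, by \eqref{isol}, $b\neq0$. Write $\cS=\cS^+\oplus\cS^-$ according to the sign of $b$, and put
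\[
 M^\pm(q)=\sum_j\bigl[H_c^{2j}(\mu^{-1}(\cS^\pm))\bigr]\,q^j .
\]

2. \emph{Comparison of $\cS^+$ with $e+\ce$.}
As a subset of $\g$, the space $\cS^+$ is $e+(\g^f\cap\ce)$. Let $\mathfrak v=[f,\ce]\subset\g_{>0}$. By $\mathfrak{sl}_2$-theory, $\operatorname{ad}e$ is injective on $\mathfrak v$ and $\ce=[e,\mathfrak v]\oplus(\g^f\cap\ce)$. Hence the map
\[
 \mathfrak v\times\cS^+\to e+\ce,\qquad (y,x)\mapsto\exp(\operatorname{ad}y)\,x,
\]
is an isomorphism on the tangent spaces at $(0,e)$. It is equivariant for contracting actions of $\xi$, so it is an isomorphism. It is also $\widehat A$-equivariant, and $K$ is $G$-equivariant. Therefore $\widetilde Q_\nu(q)$ equals $M^+(q)$ up to a power of $q$.

Since $\mu$ is proper, $\mu^{-1}(\cS^+)$ is the attracting set of $\xi$ in $Y$. It is filtered by affine bundles over the components of $Y^\nu$. By \eqref{dlp}, the resulting long exact sequences split. This proves the second assertion of the theorem. It remains to show that $\Sig E(\nu)=\pm M^+(-1)$.

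3. \emph{Three projective varieties.}
Let $\widehat\cS=\cS\oplus\BC\oplus\BC$, where the new coordinates $z_0,z_1$ have weights $(1,0)$ and $(1,1)$. Let $\pi:Y\times\BC^2\to\widehat\cS$ be the map induced by $\mu$. Call $b/a$ the \emph{slope} of a weight $(a,b)$. The only weight vector of slope $0$ is the one corresponding to $z_0$.

For a rational number $c$ that is not a slope, write $\widehat\cS=\widehat\cS_{<c}\oplus\widehat\cS_{>c}$, and define
\[
 \overline Y=\pi^{-1}(\widehat\cS\setminus0)/\kappa,\qquad
 Y_c=\pi^{-1}\bigl(\widehat\cS\setminus(\widehat\cS_{<c}\cup\widehat\cS_{>c})\bigr)/T .
\]
These are projective varieties with finite quotient singularities, of dimensions $2d+1$ and $2d$; the second may be empty. The variety $\overline Y$ maps to the weighted projective space $P=(\widehat\cS\setminus0)/\kappa$. The group $\xi$ acts on it, and $Y_c$ is the GIT quotient of $\overline Y$ at level $c$. We need $Y_c$ only for $c=\pm\varepsilon$, where $\varepsilon>0$ is small.

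For a locally closed $Z\subset\widehat\cS$ stable under $\widehat A$, let $\{Z\}$ be the Hodge--Deligne polynomial of $H^*_c(\pi^{-1}Z)$, with coefficients in the representation ring of $\Gamma$. It is additive in $Z$. Each of $\widehat\cS$, $\widehat\cS_{<c}$, $\widehat\cS_{>c}$ is the attracting subspace of a cocharacter of $T$ without zero weights. As in Step~2, it follows from \eqref{dlp} that the corresponding $\{Z\}$, and also $\{0\}$, are polynomials in the product $q$ of the two Hodge variables.

Passing to the quotient by $\kappa$ or by $T$ divides such a polynomial by $q-1$ or $(q-1)^2$. The cohomology of $\overline Y$ and $Y_c$ is pure. Hence it is even, with $H^{2j}$ of type $(j,j)$, and
\[
 P_c(q):=\sum_j[H^{2j}(Y_c)]\,q^j=\frac{\{\widehat\cS\}-\{\widehat\cS_{<c}\}-\{\widehat\cS_{>c}\}+\{0\}}{(q-1)^2}.
\]
For $c=-\varepsilon$, the two middle terms are $M^-$ and $q^2M^+$. For $c=\varepsilon$, they are $qM^-$ and $qM^+$. Thus
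\[
 P_\varepsilon(q)-P_{-\varepsilon}(q)=\frac{qM^+(q)-M^-(q)}{q-1}.
\]

Now repeat this computation without the coordinate $z_1$. The difference becomes $(M^+-M^-)/(q-1)$. The two quotients then have odd dimension, so their Poincar\'e polynomials vanish at $q=-1$, by Poincar\'e duality and the self-duality of real representations. Hence $M^+(-1)=M^-(-1)$, and
\begin{equation}\label{flip}
 P_\varepsilon(-1)-P_{-\varepsilon}(-1)=M^+(-1).
\end{equation}

4. \emph{The signature of $Y_c$.} We claim that, for the intersection form,
\begin{equation}\label{hodge}
 \Sig H^{2d}(Y_c)=P_c(-1).
\end{equation}
The action of $W$ need not commute with an ample class of $Y_c$. Instead, we use the pull-back $\ell$ of the ample GIT class of the toric variety $\bigl(\widehat\cS\setminus(\widehat\cS_{<c}\cup\widehat\cS_{>c})\bigr)/T$. Multiplication by $\ell$ commutes with $\Gamma$.

The slice $\cS$ is transverse to the nilpotent orbits, so the map from $Y_c$ to this toric variety is semismall. The direct image of $\BR[2d]$ is therefore a semisimple perverse sheaf of geometric origin, and the hard Lefschetz theorem holds for $\ell$ \cite{BBD}.

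The Hodge--Riemann relations for $\ell$ follow as in \cite{dCM}. If $\eta$ is ample, then $\ell+t\eta$ satisfies hard Lefschetz for all $t\ge0$. So the primitive subspaces of $H^{2j}(Y_c)$ vary continuously with $t$, and their Lefschetz forms stay nondegenerate. These forms are definite of sign $(-1)^j$ for $t>0$, hence also for $t=0$.

The Lefschetz decomposition for $\ell$ is $\Gamma$-stable. It gives
\[
 \Sig H^{2d}(Y_c)=\sum_{j\le d}(-1)^j\bigl([H^{2j}]-[H^{2j-2}]\bigr).
\]
Since $H^{2j}\cong H^{4d-2j}$ as representations of $\Gamma$, this is \eqref{hodge}.

5. \emph{Passing from $Y_{\pm\varepsilon}$ to $E(\nu)$.}
The equivariant cohomology $H^*_\xi(\overline Y)$ is a free module over $H^*_\xi(\mathrm{pt})=\BR[s]$. Let $\cA$ be its specialization at $s=1/m$, with the nondegenerate Poincar\'e pairing.

The components of the fixed point set of $\xi$ in $P$ are indexed by the slopes $r$. Localization on $P$ gives an orthogonal $\Gamma$-stable decomposition $\cA=\bigoplus_r\cA_r$. The component of slope $0$ is a single point. It lies in the chart $z_0\ne0$, over which $\overline Y$ is $Y\times\BC$. Therefore $\cA_0=E(\nu)$, and the form on $\cA_0$ is \eqref{form} divided by the nonzero weight of $z_1$.

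The space $F=H_\xi^{2d}(\overline Y)$ embeds into $\cA$. Its dimension is $\sum_{j\le d}\dim H^{2j}(\overline Y)$, which is $\frac12\dim\cA$ by Poincar\'e duality. It is isotropic, because a class of degree $4d$ has zero equivariant integral over a compact variety of real dimension $4d+2$. Thus $F=F^\perp$.

Restriction to the semistable locus gives a $\Gamma$-map $k_c:F\to H^{2d}(Y_c)$, which is surjective by Kirwan's theorem \cite{kirwan}. Kalkman's formula \cite{kalk} states that
\[
 \int_{Y_c}k_c(a)\,k_c(b)=C\sum_{r<c}\langle a,b\rangle_{\cA_r}\qquad(a,b\in F),
\]
where $C\neq0$ does not depend on $c$. (This is the localization formula on the symplectic cut of $\overline Y$ at level $c$, and it holds for orbifolds \cite{mein}.) Apply Lemma~\ref{lagr} to $F\subset\bigoplus_{r<c}\cA_r\oplus\bigoplus_{r>c}\cA_r$. We get
\[
 \Sig H^{2d}(Y_c)=\operatorname{sign}(C)\sum_{r<c}\Sig\cA_r .
\]
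Subtracting the equalities for $c=\varepsilon$ and $c=-\varepsilon$, and using \eqref{hodge} and \eqref{flip}, we obtain $\Sig E(\nu)=\pm M^+(-1)$.
\end{proof}

\section{The spherical unitary dual}\label{unit}

\noindent
Suppose that $\delta\nu=\nu$. Lift $\delta$ to a pinned automorphism of $\g$. It fixes $\nu$ and preserves the dense $G_0$-orbit in $\g_1$. The $\mathfrak{sl}_2$-triples chosen above are all $G_0$-conjugate, so the coset $G_0\delta$ contains an element $\sigma\in\widehat A$. This element is unique modulo $A$, and $\sigma^2\in A$. Hence $\sigma$ is a well-defined involution on $L(\nu)$ and on the coefficients of $Q_\nu$. If $-1\in W$, we take $\sigma=1$.

\begin{thm}\label{main}
Let $\nu$ be any dominant point of $V$.
\begin{itemize}
\item[\sf(i)] The signature character of the $\bullet$-form on $L(\nu)$ is $Q_\nu(-1)$.
\item[\sf(ii)] Suppose $\delta\nu=\nu$, and normalize the $*$-invariant form on $L(\nu)$ to be positive on the spherical vector. The value of its signature character at $w\in W$ is $Q_\nu(ww_0\sigma;-1)$.
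\item[\sf(iii)] $L(\nu)$ is unitary if and only if $\delta\nu=\nu$ and, for every $j$, the involution $w_0\sigma$ acts on $H_c^{2j+2\dim\ce}(\mu^{-1}(e+\ce))^A$ as $(-1)^j$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Take $A$-invariants in Theorem~\ref{sigthm}. The trivial representation of $W$ occurs with coefficient $+1$ in $Q_\nu(-1)$, and also in the signature character of the $\bullet$-form. This fixes the sign.

(ii) On $L(\nu)$ we have $\sigma x\sigma^{-1}=\delta(x)$ for $x\in\BH$. So $u=w_0\sigma$ is an orthogonal involution that commutes with $W$ and fixes the spherical vector. Put $(a,b)=\langle ua,b\rangle$. This form is symmetric, and
\[
 (xa,b)=\langle w_0\delta(x)w_0\,ua,\,b\rangle=\langle ua,\,x^*b\rangle=(a,x^*b).
\]
As $L(\nu)$ is simple, it is the required $*$-invariant form. It agrees with the $\bullet$-form on the $(+1)$-eigenspace of $u$, and with its negative on the $(-1)$-eigenspace. Now apply Theorem~\ref{sigthm}, which includes the action of $\sigma$.

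(iii) By (ii) and the second assertion of Theorem~\ref{sigthm}, the form $(\ ,\ )$ is positive definite if and only if $Q_\nu(u;-1)=Q_\nu(1;1)$. The coefficients of $Q_\nu$ are actual representations and $u^2=1$. So equality holds exactly when $u$ acts as $(-1)^j$ on the coefficient of $q^j$ for all $j$.
\end{proof}

For a nilpotent $e$ and an irreducible representation $\varphi$ of the component group $A(e)$ of its centralizer, put
\[
 Q_{e,\varphi}(q)=\sum_j[\Hom_{A(e)}(\varphi,H^{2j}(\cB_e))]\,q^j .
\]
We shall need the following known symmetry, cf.\ \cite{CH}. It also serves as a check on Theorem~\ref{sigthm}.

\begin{cor}\label{ennola}
Suppose $-1\in W$. There are signs $\epsilon(e,\varphi)$, with $\epsilon(e,1)=1$, such that
$Q_{e,\varphi}(-w;-q)=\epsilon(e,\varphi)\,Q_{e,\varphi}(w;q)$ for all $w\in W$.
\end{cor}
\begin{proof}
Take $\nu=h/2$. Then $\pi_0(A)=A(e)$ and $\cS^+=\{e\}$, so $\widetilde Q_\nu(q)=\sum_j[H^{2j}(\cB_e)]q^j$. The simple summands of $E(\nu)$ are the Iwahori--Matsumoto duals of tempered modules, and are therefore unitary \cite{lus,BM1,BM2}. The argument for Theorem~\ref{main}(iii), applied to $\Hom_A(\varphi,E(\nu))$, shows that $w_0$ acts on the coefficient of $q^j$ in $Q_{e,\varphi}$ as $\pm(-1)^j$, with a sign independent of $j$. For $\varphi=1$, look at $j=0$.
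\end{proof}

\section{Dominant regions of the Catalan and semi-Catalan arrangements}\label{reg}

\noindent
Let $\nu\in R_I$. Then $e=0$, the group $A$ is connected, and $L(\nu)$ is the whole principal series. The polynomial $Q_\nu$ depends only on $I$, and we denote it by $Q_I$. We give three descriptions of it.

Below, $q$ is a power of a large prime whenever points are counted. The \emph{Green function} of $w\in W$ is $Q_w(x)=\tr(w\cdot\mathrm{Fr},H^*(\cB_x))$, for $x\in\cN(\BF_q)$.

Let $\ce^\perp\supset\be$ be the orthogonal complement of $\ce$ for the Killing form. For a regular semisimple $y\in\g$, the \emph{Hessenberg variety} is
\[
 \Hess_I(y)=\{gB\mid \Ad(g^{-1})y\in\ce^\perp\}.
\]
It is smooth and paved by affine spaces \cite{DPS}. The group $W$ acts on its cohomology by monodromy, and this coincides with Tymoczko's dot action \cite{tym,BrC,BaC}. Put $P_I(q)=\sum_j[H^{2j}(\Hess_I(y))]q^j$.

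Finally, for a real representation $U$ of $W$, define the graded $\BR[V]$-module
\[
 D_I(U)=\{\theta\in\BR[V]\otimes U\mid (1\otimes(1-s_\gamma))\theta\ \text{ is divisible by $\gamma$ for all }\gamma\in\Delta^+\setminus I\}.
\]

\begin{thm}\label{three}
We have:
\begin{itemize}
\item[\sf(i)] $\displaystyle Q_I(w;q)=q^{-\dim\ce}\sum_{x\in\ce(\BF_q)}Q_w(x)$.
\item[\sf(ii)] $\displaystyle Q_I(w;q)=\frac{(1-q)^n}{\det(1-qw)}\,P_I(w;q)$.
\item[\sf(iii)] The module $D_I(U)$ is free. If $U$ is irreducible and $d_1,\dots,d_{\dim U}$ are the degrees of a homogeneous basis, then $U$ occurs in $Q_I(q)$ with multiplicity $\sum_i q^{d_i}$.
\end{itemize}
In particular, the signature of the $\bullet$-form on $\Hom_W(U,L(\nu))$ is $\sum_i(-1)^{d_i}$.
\end{thm}

\begin{proof}
(i) The part of $\mu^{-1}(\ce)$ lying over a Bruhat cell of $\cB$ is a vector bundle over that cell. So Frobenius acts on $H_c^{2j}(\mu^{-1}(\ce))$ as $q^j$, and (i) is the trace formula.

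(ii) Let $y$ be a regular semisimple element of $\g(\BF_q)$ whose centralizer is a torus $T_w$ of type $w$. Let $\psi$ be a nontrivial additive character of $\BF_q$, and put $N=\#\Delta^+$. Kazhdan's theorem \cite{kaz} says that
\[
 Q_w(x)=\det(w)\,q^{-N}\sum_{y'\in G(\BF_q)y}\psi\bigl((x,y')\bigr).
\]
Averaging over $x\in\ce(\BF_q)$ leaves only the terms with $y'\in\ce^\perp$. We count these through the set of $g\in G(\BF_q)$ with $\Ad(g^{-1})y\in\ce^\perp$, and get
\[
 Q_I(w;q)=\det(w)\,q^{-N}\,\frac{\#B(\BF_q)}{\#T_w(\BF_q)}\ \#\Hess_I(y)(\BF_q).
\]
Here $\#B(\BF_q)=q^N(q-1)^n$ and $\#T_w(\BF_q)=(-1)^n\det(w)\det(1-qw)$. The last factor is $P_I(w;q)$, by the definition of monodromy. This proves (ii).

(iii) The torus-equivariant cohomology ring $R$ of $\Hess_I(y)$ consists of the maps $F:W\to\BR[V]$ such that $F(w)-F(ws_\gamma)$ is divisible by $w\gamma$ for all $w\in W$ and $\gamma\in\Delta^+\setminus I$. The dot action is $(vF)(w)=v\bigl(F(v^{-1}w)\bigr)$; see \cite{tym,AHMMS}.

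The ring $R$ is free over the constant maps. So it is Cohen--Macaulay, and its graded character is $P_I(w;q)/\det(1-qw)$. By (ii), this equals $Q_I(w;q)/(1-q)^n$.

The maps $w\mapsto w(p)$, for $p\in\BR[V]$, form a second polynomial subring of $R$, which is fixed by $W$. The ring $R$ is finite over it, hence free. Therefore the direct summand $(R\otimes U)^W$ of $R\otimes U$ is free over this subring.

An element of $(R\otimes U)^W$ is determined by its value $\theta\in\BR[V]\otimes U$ at $w=1$. The only condition on $\theta$ is that $\theta-(s_\gamma\otimes s_\gamma)\theta$ be divisible by $\gamma$ for $\gamma\in\Delta^+\setminus I$. Since $s_\gamma$ acts trivially on $\BR[V]/(\gamma)$, this means $\theta\in D_I(U)$. Comparing Hilbert series gives (iii). The last assertion now follows from Theorem~\ref{main}(i).
\end{proof}

The module $D_I(V)$ is the module of logarithmic derivations of the arrangement $\{\ker\gamma\mid\gamma\in\Delta^+\setminus I\}$, and $D_I(\wedge^kV)$ is its module of logarithmic $k$-derivations. This arrangement is free, and its exponents $m_1,\dots,m_n$ form the partition dual to the distribution of heights in $\Delta^+\setminus I$ \cite{ABCHT}. Consequently $D_I(\wedge^kV)=\wedge^kD_I(V)$, and we obtain the following.

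\begin{cor}\label{ext}
The signature of the $\bullet$-form on $\Hom_W(\wedge^kV,L(\nu))$ is the coefficient of $t^k$ in $\prod_{i=1}^n\bigl(1+(-1)^{m_i}t\bigr)$. If $-1\in W$, then the number of negative eigenvalues of the $*$-form on $\Hom_W(V,L(\nu))$ is the number of even $m_i$.
\end{cor}

We now turn to nilpotent orbits. Take $q\equiv1\pmod3$. Then each orbit $\cO$ has a split element $e$, and the Green functions are given by
\[
 Q_w(x)=\sum_\varphi\varphi(a_x)\,Q_{e,\varphi}(w;q)\qquad(x\in\cO(\BF_q)).
\]
Here $a_x$ is the conjugacy class of $A(e)$ that labels the rational orbit of $x$ \cite{shoji}. For each pair $(e,\varphi)$ with $Q_{e,\varphi}\neq0$, put
\[
 m_{e,\varphi}(q)=q^{-\dim\ce}\sum_{x\in(\ce\cap\cO)(\BF_q)}\varphi(a_x).
\]
By Theorem~\ref{three}(i),
\begin{equation}\label{expand}
 Q_I(q)=\sum_{(e,\varphi)}m_{e,\varphi}(q)\,Q_{e,\varphi}(q).
\end{equation}
The nonzero $Q_{e,\varphi}$ are triangular with respect to the irreducible characters \cite{BoM}, so they form a basis of the class functions on $W$ over $\mathbb Q(q)$. Hence each $m_{e,\varphi}$ is a rational function of $q$. Since $q^{\dim\ce}m_{e,\varphi}(q)$ takes integer values, it is a polynomial.

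If $-1\in W$, call an irreducible representation of $W$ \emph{even} or \emph{odd} according to the sign by which $-1$ acts on it.

\begin{thm}\label{even}
Suppose $-1\in W$. The following conditions on $I$ are equivalent.
\begin{itemize}
\item[\sf(a)] $L(\nu)$ is unitary for $\nu\in R_I$.
\item[\sf(b)] For every irreducible $U$, all the degrees of $D_I(U)$ have the parity of $U$.
\item[\sf(c)] For every irreducible $U$, the multiplicity of $U$ in $P_I(q)$ is $(1+q)^n$ times a polynomial having the parity of $U$.
\item[\sf(d)] $m_{e,\varphi}(-q)=\epsilon(e,\varphi)\,m_{e,\varphi}(q)$ for all pairs $(e,\varphi)$.
\end{itemize}
If they hold, then $\#(\ce\cap\cO)(\BF_q)$ is an even polynomial in $q$ for every nilpotent orbit $\cO$. In particular, every nonempty intersection $\ce\cap\cO$ has even dimension.
\end{thm}

\begin{proof}
By Theorem~\ref{main}(iii), condition (a) says that $Q_I$ is invariant under the substitution $(w,q)\mapsto(-w,-q)$. This is (b), by Theorem~\ref{three}(iii).

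The function $\det(1-qw)$ is invariant under the same substitution. So, by Theorem~\ref{three}(ii), condition (a) says that $(1-q)^nP_I(w;q)$ is invariant. Let $p(q)$ be the multiplicity of $U$ in $P_I(q)$. If $(1-q)^np(q)$ is even or odd, then $(1+q)^n$ divides $p$, and the quotient has the same parity. The converse is clear. Thus (a) is equivalent to (c).

The equivalence of (a) and (d) follows from \eqref{expand}, Corollary~\ref{ennola}, and the linear independence of the $Q_{e,\varphi}$.

Finally, assume (d). For $e=0$ it shows that $\dim\ce$ is even. Since $\epsilon(e,1)=1$, the polynomial $\#(\ce\cap\cO)(\BF_q)=q^{\dim\ce}m_{e,1}(q)$ is even.
\end{proof}

\subs{Short antichains}
Let $\g$ be simple with two root lengths, and let $\Delta_s$ be the root system formed by the short roots, with Weyl group $W_s$. Define the algebra $\BH_s$ by replacing the right-hand side of \eqref{rel} with $0$ for the long simple roots. The dominant regions of the semi-Catalan arrangement correspond to the short antichains \cite{pan}. For $\nu$ in such a region, let $L_s(\nu)$ be the spherical $\BH_s$-module with central character $W\nu$. Let $I$ be the ideal of $\Delta_s^+$ consisting of the roots $\gamma$ with $\gamma(\nu)>1$, and define $D^s_I(U)$ by imposing the divisibility conditions only for $\gamma\in\Delta_s^+\setminus I$.

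\begin{cor}
The module $D^s_I(U)$ is free. For irreducible $U$, the signature of the $\bullet$-form on $\Hom_W(U,L_s(\nu))$ is $\sum_i(-1)^{d_i}$, where the $d_i$ are the degrees of $D^s_I(U)$. The module $L_s(\nu)$ is unitary if and only if, for every irreducible $U$, all the $d_i$ have the parity of $U$.
\end{cor}
\begin{proof}
Let $W'$ be the group generated by the long simple reflections. It preserves $\Delta_s^+$, and $W=W_s\rtimes W'$. Accordingly $\BH_s=\BH(\Delta_s)\rtimes W'$.

As $\nu$ is regular, the $W'$-conjugates of the spherical $\BH(\Delta_s)$-module $L(\nu)$ have distinct central characters. So the induced module is simple, and it equals $L_s(\nu)$. Its $\bullet$-form is the induced form, with signature character $\operatorname{Ind}_{W_s}^WQ_I(-1)$. Now use Frobenius reciprocity and Theorem~\ref{three} for $\Delta_s$. Since $w_0=-1$ here, the $*$-form is $\langle w_0\,\cdot\,,\cdot\,\rangle$, and the last assertion follows.
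\end{proof}

\section{Some numerical complements}\label{numer}

\subs{Ideals defined by height}
Let $\g$ be simple with exponents $e_1,\dots,e_n$, and let $I$ consist of the roots of height greater than $k$. Then $m_i=\min(e_i,k)$. Suppose $-1\in W$, so that all the $e_i$ are odd. By Corollary~\ref{ext}, the $*$-form on $\Hom_W(V,L(\nu))$ is positive definite for odd $k$. For even $k$, it has exactly $\#\{i\mid e_i>k\}$ negative eigenvalues.

\subs{Type $\mathbf G_2$}
Let $\alpha$ and $\beta$ be the short and the long simple root, and put $r=\#(\Delta^+\setminus I)$. We apply Theorem~\ref{even}(b).

For $r\ge1$, the degrees of $D_I(V)$ are $1$ and $r-1$; for $r=0$, they are $0,0$. Since $V$ is odd, we must have $r\in\{2,4,6\}$. For these three ideals, $\Delta^+\setminus I$ contains an odd number of long roots and an odd number of short roots. This settles the one-dimensional representations.

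It remains to consider the second two-dimensional representation $U$, which is even. Its two degrees add up to $r$. For $r=2$ they are $1,1$, and for $r=6$ they are the fake degrees $2,4$.

Let $r=4$. An element of degree $1$ in $D_I(U)$ is a linear map $V\to U$ that sends $\ker\gamma$ into the fixed line of $s_\gamma$, for each $\gamma\in\Delta^+\setminus I$. The reflections in the orthogonal roots $\beta$ and $2\alpha+\beta$ have the same fixed line in $U$, so the image of the map lies in this line. The fixed lines for $\alpha$ and $\alpha+\beta$ are different from it, so the map is zero. Hence the degrees are $2,2$.

Thus the unitary regions are those with $I=\varnothing$ and $I=\{3\alpha+\beta,\,3\alpha+2\beta\}$, in agreement with \cite{muic}. The second ideal meets the minimal orbit in $q^2-1$ points, as Theorem~\ref{even} requires.

\begin{rems}\label{open}
1. The lists in \cite{barb,ciu,BC1} show that every unitary region is a single alcove. We have not been able to deduce this from Theorem~\ref{even} without the classification.

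2. The modules $D_I(U)$ make sense for arbitrary positive parameters $k_\gamma$ depending on the root length: one imposes the divisibility conditions for the roots with $\gamma(\nu)<k_\gamma$. It is natural to ask whether their degrees still give the signatures. We have proved this for equal parameters, and for the limiting case in which the long parameter is zero.
\end{rems}

\end{document}
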